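\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\mf}{\mathfrak}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\bc}{\mathbf c}
\newcommand{\CZ}{\mathcal Z}
\newcommand{\CM}{\mathcal M}
\newcommand{\OO}{\mathbb O}
\newcommand{\vv}{[v^{\pm1}]}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\begin{center}
{\LARGE\bfseries Modular transformations of irreducible\\ characters of affine Lie algebras\par}
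\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace*{5mm}

\noindent
{\small\textbf{Abstract.}
We classify the irreducible highest weight modules of non-critical level over an untwisted affine Lie algebra whose characters generate finite dimensional representations of $SL_2(\Z)$. They are the modules attached, through Kazhdan--Lusztig cells, to distinguished nilpotent orbits in full rank. More generally, the $S$-transform of an irreducible character is an integral of Verma characters, and the nilpotent orbit determines the dimension of the support of this integral. We deduce that a simple affine vertex algebra is quasi-lisse if and only if its character generates a finite dimensional representation of $SL_2(\Z)$. We also prove the conjecture of Kac and Wakimoto on the asymptotics of characters for all irreducible highest weight modules of non-critical level.}

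\section{Introduction}

Let $\g$ be a simple Lie algebra of rank $\ell$, with Cartan subalgebra $\h$, positive roots $\Delta_+$ and root lattice $Q$, and let $\widehat\g$ be its untwisted affinisation. We fix a level $k$ with $\kappa=k+h^\vee\neq0$. The irreducible $\widehat\g$-module $L(\la)$ of level $k$ and highest weight $\la\in\h^*$ has the normalised character
\[
\chi_\la(\tau,z)=\tr_{L(\la)}e^{2\pi i z}q^{L_0-c/24},\qquad q=e^{2\pi i\tau},\quad z\in\h .
\]
This is a meromorphic function on $\{\operatorname{Im}\tau>0\}\times\h$ \cite{GK}, and $SL_2(\Z)$ acts on such functions by
\begin{equation}\label{eq:slash}
\Bigl(\chi\Big|\begin{pmatrix}a&b\\c&d\end{pmatrix}\Bigr)(\tau,z)
=e^{-\pi i k\frac{c(z|z)}{c\tau+d}}\,\chi\Bigl(\frac{a\tau+b}{c\tau+d},\frac{z}{c\tau+d}\Bigr).
\end{equation}
We call $L(\la)$ \emph{quasi-modular} if the translates of $\chi_\la$ span a finite dimensional space. This is the form of modular invariance one expects from finite dimensionality of genus-one conformal blocks. It allows the logarithmic terms that appear in the absence of semisimplicity.

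Admissible modules are quasi-modular, by the work of Kac and Wakimoto \cite{KW88}. Arakawa, van Ekeren and Li \cite{AvEL} have explained this by extending Zhu's theorem \cite{Zhu} to a class of quasi-lisse vertex algebras \cite{AK}. Their theorem has a finiteness hypothesis and a semisimplicity hypothesis, and for the simple affine vertex algebra $L_k(\g)=L(0)$ they verify the latter at admissible levels. In this article we answer three questions which this leaves open. Which irreducible modules are quasi-modular? What happens for the others? Is the quasi-lisse condition on $L_k(\g)$ necessary for modularity?

The answers depend on a single integer. Suppose that $\kappa\in\Q_{>0}$. The integral Weyl group of $\la$ is then the affine Weyl group of a semisimple group $G$ of rank at most $\ell$, and $\la$ determines an element $x_\la$ of it (Section \ref{sec:char}). Lusztig attaches to the two-sided cell of $x_\la$ a nilpotent orbit of $G$. If $F$ is the reductive centraliser of this orbit, we define the \emph{defect} of $\la$ by
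\[
\df(\la)=\ell-\rk G+\rk F .
\]
For $\kappa\notin\Q_{>0}$ we put $\df(\la)=\ell$. Thus $\df(\la)=0$ means that $\kappa\in\Q_{>0}$, that $\rk G=\ell$, and that the orbit is distinguished. The last condition is equivalent to finiteness of the cell.

Our first theorem describes the action of $S=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. We write $\chi_{M(\mu)}$ for the normalised character of the Verma module $M(\mu)$.

\begin{thm}\label{thm:S}
Let $\kappa\in\Q_{>0}$ and $\la\in\h^*$. The Fourier transform $S_\la$ of the numerator of $\chi_\la$, defined in \eqref{eq:kernel}, is a distribution on $\h_\R^*$, and
\[
\chi_\la|S=i^{|\Delta_+|}\kappa^{-\ell/2}\int_{\h^*_\R}S_\la(\xi)\,\chi_{M(\xi-\rho)}\,d\xi .
\]
The least $d$ such that $S_\la$ is supported on a locally finite union of rational affine subspaces of dimension at most $d$ is $\df(\la)$.
\end{thm}

The defect is therefore the dimension of the continuous spectrum in the $S$-transform. The case of discrete spectrum leads to the classification.

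\begin{thm}\label{thm:class}
Let $k\neq-h^\vee$ and $\la\in\h^*$. The following are equivalent.
\begin{enumerate}
\item[(1)] $L(\la)$ is quasi-modular.
\item[(2)] $\kappa\in\Q_{>0}$, and the product of $\chi_\la$ with the Weyl--Kac denominator is a finite linear combination of $z$-derivatives of theta series $\sum_{\nu\in\nu_0+L}q^{(\nu|\nu)/2\kappa}e^{2\pi i(\nu|z)}$, where $L\subset Q$ has finite index and $\nu_0\in Q\otimes\Q$.
\item[(3)] $\df(\la)=0$.
\end{enumerate}
\end{thm}

For vertex algebras we obtain a converse to the modularity results of \cite{AK,AvEL}.

\begin{thm}\label{thm:QL}
Let $k\ne-h^\vee$. The following are equivalent.
\begin{enumerate}
\item[(1)] $L_k(\g)$ is quasi-lisse.
\item[(2)] Every irreducible highest weight $L_k(\g)$-module is quasi-modular.
\item[(3)] $L_k(\g)$ is quasi-modular.
\end{enumerate}
\end{thm}

One of the main uses of modular invariance is to find the behaviour of characters as $\tau\to0$. Kac and Wakimoto conjectured that asymptotics of the modular shape hold for irreducible positive energy representations in general \cite[Conjecture 1]{KW88}. We prove this for $\widehat\g$ at every non-critical level.

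\begin{thm}\label{thm:asym}
Let $k\neq-h^\vee$ and $\la\in\h^*$. Suppose either that $y\in\h_\R$ satisfies $0<\al(y)<1$ for all $\al\in\Delta_+$, or that $y=0$ and $\la$ is dominant integral for $\g$. Then there are $\mathbf A\in\C^\times$, $\mathbf w\in\Z$ and $\mathbf g\in\Q$ such that
\[
\chi_\la(i\beta,-i\beta y)\sim\mathbf A\,\beta^{\mathbf w/2}e^{\pi\mathbf g/12\beta}\qquad\text{as }\beta\downarrow0 .
\]
\end{thm}

In particular every $L_k(\g)$ with $k\neq-h^\vee$ has an asymptotic datum in the sense of \cite{AvEM}, whether or not it is quasi-lisse.

We outline the proof. By the character formula of Kashiwara and Tanisaki \cite{KT}, the numerator of $\chi_\la$ is given by a coordinate function $D_x$ of the Kazhdan--Lusztig basis. The problem is to find the linear recurrences that $D_x$ satisfies along the translation lattice. Translates of $D_x$ involve the cells between $x$ and the identity, and these can be infinite even when the cell of $x$ is finite. Our main step, Proposition \ref{prop:main}, shows that they never raise the dimension of the spectrum. It is an induction over cells, in which each step is a Euclidean division in Lusztig's asymptotic algebra.

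The closest earlier results are the following. Kac and Wakimoto \cite{KW18} found, partly conjecturally, non-admissible characters whose numerators have linear coefficients. Bezrukavnikov, Kac and Krylov \cite{BKK} explained these by the subregular cell, and Krylov and Suzuki \cite{KS} treated that cell in non simply laced types. An appendix to \cite{KS}, written with Bezrukavnikov, proves quasi-polynomiality of antispherical coefficients for the nilpotent elements called very distinguished there, and \cite{KS} suggests modular consequences. Theorem \ref{thm:class} covers all distinguished orbits and all highest weights, and shows that there are no other examples. A relation between the quasi-lisse property, distinguished orbits and cells was conjectured by Shan, Yan and Zhao \cite{SYZ}. The quasi-lisse levels have been listed by Adamovi\'c, Dai and Sun \cite{ADS}, and we use their Wakimoto embedding in the proof of Theorem \ref{thm:QL}. Continuous $S$-kernels appear in examples in the work of Creutzig, Ridout and Milas \cite{CR,CrM}.

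On the Hecke algebra side we rely on Lusztig's theory of cells and on the description of the asymptotic algebra by Bezrukavnikov and Ostrik \cite{B,BO}. The element by which we divide is implicit in Lusztig's proof that his homomorphism becomes an isomorphism after completion \cite{L87}, and it plays the role of the form of an affine cellular algebra \cite{KX}.

We do not treat the critical level, and we do not determine the number of derivatives in Theorem \ref{thm:class} or the constants in Theorem \ref{thm:asym}. Nor do we decide whether the quasi-lisse condition is necessary for modularity beyond affine vertex algebras.

\section{Characters, cells, and nilpotent orbits}

This section collects the known results that we need. We identify $\h$ with $\h^*$ by the invariant form for which long roots have square length $2$.

\subsection{The character formula}\label{sec:char}

Put $g_\nu(\tau,z)=q^{(\nu|\nu)/2\kappa}e^{2\pi i(\nu|z)}$, and let
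\[
A(\tau,z)=q^{\dim\g/24}e^{2\pi i(\rho|z)}\prod_{n\geq1}(1-q^n)^\ell\prod_{\al\in\Delta_+}(1-q^{n-1}e^{-2\pi i(\al|z)})(1-q^ne^{2\pi i(\al|z)})
\]
be the Weyl--Kac denominator. It transforms under $SL_2(\Z)$ with weight $\ell/2$, level $h^\vee$ and a multiplier \cite[Chapter 13]{Kac}. In particular
\begin{equation}\label{eq:AS}
A(-1/\tau,z/\tau)=(-i)^{|\Delta_+|}(-i\tau)^{\ell/2}e^{\pi ih^\vee(z|z)/\tau}A(\tau,z).
\end{equation}
We have $\chi_{M(\nu-\rho)}=g_\nu/A$, and
\[
\Theta_\la:=A\chi_\la=\sum_{\nu\in\la+\rho+Q}n_\la(\nu)g_\nu
\]
for certain integers $n_\la(\nu)$. We call the function $n_\la$ the \emph{numerator} of $L(\la)$.

The Weyl group of $\widehat\g$ acts on $\h^*$ by affine maps, with translation subgroup $\kappa Q^\vee$. A real root $\al+n\delta$ gives the affine function $\nu\mapsto2((\nu|\al)+n\kappa)/(\al|\al)$. We call the root integral if this function is an integer at $\la+\rho$. The reflections in the integral roots generate a Coxeter group $W=W(\la)$, which preserves $\la+\rho+Q$.

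Let $\kappa\in\Q_{>0}$. Every reflecting hyperplane of $W$ is then parallel to infinitely many others, so $W$ is a product, possibly empty, of irreducible affine Weyl groups. Thus $W=W_0\ltimes X$, where $W_0$ and $X$ are the Weyl group and the root lattice of an adjoint semisimple group $G$. The lattice $X$ acts by translations, which identifies it with a sublattice of $Q$. The orbit $W(\la+\rho)$ contains a unique point $\nu_+$ at which all positive integral roots are nonnegative. Its stabiliser is a finite standard parabolic subgroup $W_I$. We let $x_\la$ be the longest element with $x_\la\nu_+=\la+\rho$.

Let $C_y=\sum_wP_{w,y}(1)w$ be the Kazhdan--Lusztig basis of $\C[W]$, and define functionals $D_x$ by $D_x(C_y)=\delta_{x,y}$. Up to sign, $D_x(w)$ is the value at $1$ of an inverse Kazhdan--Lusztig polynomial.

\begin{thm}[{\cite[Theorem 1.1]{KT}}]\label{thm:KT}
If $\kappa\notin\Q_{>0}$ then $n_\la$ has finite support. If $\kappa\in\Q_{>0}$ then $n_\la$ is supported on $W\nu_+$, and
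\[
n_\la(w\nu_+)=\sum_{w'\in W_I}D_{x_\la}(ww').
\]
\end{thm}

\subsection{The asymptotic algebra}\label{sec:J}

Our references here are \cite{L87} and \cite[Chapters 14, 15 and 18]{L03}. Let $H$ be the Hecke algebra of $W=W_0\ltimes X$ over $\C\vv$. We denote its Kazhdan--Lusztig basis again by $C_y$, so that $C_s^2=(v+v^{-1})C_s$. Let $E$ be the $\C$-span of this basis. Then $H=E\vv$, and setting $v=1$ identifies $E$ with $\C[W]$.

The preorder $\leq_L$ is generated by the relations $x\leq_Ly$ if $C_x$ occurs in some $C_sC_y$. If $x\leq_Ly$ then Lusztig's $a$-function satisfies $a(x)\geq a(y)$, with equality only when $x$ and $y$ lie in the same left cell. Elements of a left cell have the same right descent set.

There are finitely many two-sided cells. We number them $\bc_1,\dots,\bc_n$ so that the values $a_j=a(\bc_j)$ are nondecreasing. The $C_y$ with $y\in\bc_i$, $i\geq j$, span a two-sided ideal $H^j$. Thus $H^1=H$ and $H^{n+1}=0$.

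The asymptotic algebra $J_j$ has a basis $t_y$, $y\in\bc_j$. Its structure constants are the coefficients of $v^{\pm a_j}$ in those of $H^j/H^{j+1}$. Its unit is $\sum t_d$, summed over the distinguished involutions in $\bc_j$. Each left cell spans a left ideal, and there is a linear form $\operatorname{tr}$ on $J_j$ with $\operatorname{tr}(t_xt_y)=\delta_{xy,1}$.

Let $p_j:H\to J_j\vv$ be the $\C\vv$-linear map which sends $C_y$ to $t_y$ if $y\in\bc_j$ and to $0$ otherwise. Put
\[
\phi_j(b)=p_j\Bigl(b\sum_dC_d\Bigr),\qquad u_j=\phi_j\Bigl(\sum_dC_d\Bigr).
\]

\begin{lemma}\label{lem:phi}
The map $\phi_j:H\to J_j\vv$ is an algebra homomorphism which kills $H^{j+1}$, and $b\in H$ acts on $H^j/H^{j+1}=J_j\vv$ as left multiplication by $\phi_j(b)$. Moreover:
\begin{enumerate}
\item[(1)] The highest and lowest terms of $u_j$ are $v^{a_j}$ and $v^{-a_j}$.
\item[(2)] If $y\in\bc_j$ then $\phi_j(C_y)=t_yu_j$.
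\item[(3)] If $y\notin\bc_j$ then $\phi_j(C_y)$ involves only powers $v^i$ with $|i|<a_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
By property P15 of \cite[14.2]{L03}, the left action of $H$ on $J_j\vv$ commutes with right multiplication by $J_j$. This gives the first assertion. The right action of $H$ likewise commutes with left multiplication, which gives (2). By the definition of $a$, only powers $v^i$ with $|i|\leq a_j$ occur in $\phi_j(C_y)$. By property P8 the coefficient of $v^{\pm a_j}$ is $t_y$ for $y\in\bc_j$, and zero otherwise. This gives (1) and (3).
\end{proof}

\subsection{Nilpotent orbits}

Let $T\subset G$ be a maximal torus, so that $\C[T]=\C[X]$. The centre of $H$ is $\CZ=\C[T]^{W_0}\vv$, by Bernstein's theorem. At $v=1$ this becomes the inclusion $\C[X]^{W_0}\subset\C[W]$.

Lusztig \cite[Theorems 4.8 and 8.1]{L89} has constructed a bijection $\bc_j\mapsto\OO_j$ onto the set of nilpotent orbits of $G$. The codimension of $\OO_j$ in the nilpotent cone is $2a_j$, and $\bc_j$ is finite exactly when $\OO_j$ is distinguished. Choose a homomorphism $SL_2\to G$ associated with $\OO_j$ whose diagonal cocharacter $h_j$ takes values in $T$. Let $F_j$ be the centraliser of its image. It is contained in the Levi subgroup $M_j=Z_G(h_j)$.

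\begin{thm}[Bezrukavnikov--Ostrik]\label{thm:BO}
There is a homomorphism from the representation ring of $F_j$ to the centre of $J_j$ with the following properties.
\begin{enumerate}
\item[(1)] As a module with basis, $J_j$ is a finite direct sum. The basis of each summand consists of the irreducible representations of a finite central extension $F'$ of a finite index subgroup of $F_j$ on which the kernel acts by a given character. The action is by tensor product.
\item[(2)] If $z\in\CZ$ is the character of a $G$-module $U$, with weight spaces $U_i$ for $h_j$, then $\phi_j(z)=\sum_i(\epsilon v)^i[U_i]$. Here $\epsilon=\pm1$ is a fixed sign, whose value plays no role.
\end{enumerate}
\end{thm}

Part (1) follows from \cite[Theorems 2 and 4, and Section 5.1]{BO}. Part (2) is \cite[Theorem 1]{BO} at the level of Grothendieck groups. Indeed $z$ is the class of Gaitsgory's central sheaf \cite{Ga}, whose weight filtration is its monodromy filtration, as recalled in the proof of the proposition following that theorem.

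Let $K_j\subset\C[T]$ be the ring of class functions on $M_j$. By restriction to $F_j$ it maps to the centre of $J_j$, and part (2) says that
\begin{equation}\label{eq:centre}
z\in\CZ\quad\text{acts on $J_j\vv$ through the function}\quad z\bigl(t\,h_j(\epsilon v)\bigr)\in K_j\vv .
\end{equation}

We recall a fact about a disconnected reductive group \cite{Seg,We}. Each of its components contains a \emph{Cartan coset} $\sigma T'$, where $T'$ is a torus and $\sigma$ is an element of finite order commuting with $T'$. Every semisimple element of the component is conjugate into $\sigma T'$. By the Weyl integration formula, the average of a class function over the corresponding component of a maximal compact subgroup is the constant term of its restriction to $\sigma T'$ multiplied by a fixed Laurent polynomial. Since centralisers of tori in $M_j$ are connected, the image in $M_j$ of a Cartan coset of $F_j$ or $F'$ is $M_j$-conjugate into $T$.

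By a \emph{monomial} in the group algebra of an abelian group we mean a root of unity times a group element. A \emph{monomial point} of $T$ is a homomorphism from $X$ to the group of monomials. Functions on $T$ can be evaluated at such points.

\begin{lemma}\label{lem:coord}
Let $x\in\bc_j$.
\begin{enumerate}
\item[(1)] The coefficient of $t_x$, as a functional on $J_j$, is a finite sum of maps $l\circ r$ of the following kind. There is a lattice $\Lambda$ of rank at most $\rk F_j$ and a monomial point $m$ over $\C[\Lambda]$. The linear map $r:J_j\to\C[\Lambda]$ satisfies $r(fb)=f(m)r(b)$ for $f\in K_j$. The functional $l$ is a finite linear combination of coefficients.
\item[(2)] There is a subtorus of $T$ of dimension $\rk F_j$ on which every $f\in K_j$ with $ft_x=0$ vanishes.
\end{enumerate}
\end{lemma}

\begin{proof}
Project to the summand in Theorem \ref{thm:BO} which contains $t_x$, and regard its elements as class functions on $F'$. For (1), let the maps $r$ be the restrictions to Cartan cosets, and use orthogonality of characters. For (2), the character $t_x$ is nonzero at the identity. Hence $f$ vanishes on a maximal torus of $F_j$, and so on a conjugate of it in $T$.
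\end{proof}

\begin{lemma}\label{lem:sep}
For each $j$ there is an element $z_j\in\CZ\cap H^j$ which is a product in $\C[T]\vv$ of factors $e^\mu-v^i$ with $\mu\in X$ and $\langle\mu,h_j\rangle\neq i$.
\end{lemma}

\begin{proof}
Let $j'<j$, and let $\sigma T'\subset T$ be an $M_{j'}$-conjugate of a Cartan coset of $F_{j'}$. Then $T'$ fixes an element $e\in\OO_{j'}$ of weight $2$ for $h_{j'}$.

Suppose that $wh_j-h_{j'}$ is a rational cocharacter of $T'$ for some $w\in W_0$. Then $e$ has weight $2$ for $wh_j$. The orbit $\OO_j$ meets this weight space in a dense subset, so $\OO_{j'}\subset\overline{\OO}_j$. This is impossible, because the two orbits are distinct and $\dim\OO_{j'}\geq\dim\OO_j$.

We may therefore choose $\mu\in X$, trivial on $T'$, with $\langle\mu,wh_j-h_{j'}\rangle\neq0$ for all $w$. Passing to a multiple, we may assume that $\mu$ is trivial on $\sigma$ and on $h_{j'}(\epsilon)$. The element
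\[
\prod_{w\in W_0}\bigl(e^{w\mu}-v^{\langle\mu,h_{j'}\rangle}\bigr)\in\CZ
\]
vanishes on $\sigma T'h_{j'}(\epsilon v)$. By \eqref{eq:centre}, the product of these elements over the components of $F_{j'}$ kills $H^{j'}/H^{j'+1}$. The further product $z_j$ over all $j'<j$ satisfies $z_jH\subset H^j$.
\end{proof}

\section{Recurrences for the dual Kazhdan--Lusztig basis}\label{sec:rec}

In this section we determine the dimension of the spectrum of the translation lattice on $D_x$.

We fix a lattice $\Lambda$ and put $R=\C[\Lambda\otimes\Q]$. Its group of monomials $\CM$ is divisible. A subscript $R$ denotes extension of scalars from $\C$. For a monomial point $m$, a monomial $\zeta$ and a cocharacter $h$ of $T$, we define ideals of $\CZ_R$ by
\begin{align*}
\mf p(m,\zeta)&=\ker\bigl(\CZ_R\to R,\quad z\mapsto z(m)|_{v=\zeta}\bigr),\\
\mf q(m,h)&=\ker\bigl(\CZ_R\to R\vv,\quad z\mapsto z(m\,h(v))\bigr).
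\end{align*}
An ideal is of \emph{point type} if it contains a finite product of ideals $\mf p(m,\zeta)$. It is of \emph{curve type} if it contains a finite product of ideals $\mf q(m,h)$. Since $\mf q(m,h)+(v-\zeta)=\mf p(mh(\zeta),\zeta)$, we have
\begin{equation}\label{eq:cut}
\mf b\text{ of curve type},\ \zeta_i\in\CM\quad\Longrightarrow\quad\mf b+\Bigl(\prod_i(v-\zeta_i)\Bigr)\text{ of point type}.
\end{equation}

For an $R$-linear map $g:N_1\to N_2$ we write $g[v]:N_1\vv\to N_2\vv$ for the map obtained by applying $g$ to each coefficient. If $N_2$ already has an action of $v$, this action is ignored in forming $N_2\vv$.

\begin{defn}
An $R$-linear map $g:E_R\to N$ is \emph{recurrent} if $g[v]$ kills $\mf bH_R$ for some ideal $\mf b$ of curve type.
\end{defn}

Sums of recurrent maps are recurrent, and so is a recurrent map followed by any $R$-linear map.

\begin{prop}\label{prop:main}
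The following statements hold for each $j$.
\begin{enumerate}
\item[$(\mathrm A_j)$] Let $\psi:H_R\to N$ be a homomorphism of $R\vv$-modules which kills $H^{j+1}_R$ and $\mf aH_R$, where $\mf a$ is of point type. Then $\psi|_{E_R}$ is recurrent.
\item[$(\mathrm B_j)$] Let $r:J_{j,R}\to N$ be an $R$-linear map such that $r[v]$ kills $\mf bJ_{j,R}\vv$, where $\mf b$ is a finite product of ideals $\mf q(m,h_j)$. Then $r\circ p_j:E_R\to N$ is recurrent.
\end{enumerate}
\end{prop}

\begin{proof}
The statement $(\mathrm A_0)$ is trivial. We assume $(\mathrm A_{j-1})$, and abbreviate $J=J_{j,R}$, $K=K_{j,R}$, $h=h_j$ and $u=u_j$. By the \emph{coefficients} of $z\in\CZ_R$ we mean the coefficients in $K$ of the Laurent polynomial $z(t\,h(\epsilon v))$.

\emph{Proof of $(\mathrm B_j)$.} Let $\mf m\subset K$ be the ideal generated by the coefficients of the elements of $\mf b$. By \eqref{eq:centre}, $r$ factors through the algebra $B=J/\mf mJ$. Let $\bar p,\bar\phi:H_R\to B\vv$ be induced by $p_j$ and $\phi_j$. Then $\bar\phi$ kills $\mf bH_R$, and it suffices to show that $\bar p|_{E_R}$ is recurrent.

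Consider the remainder map
\[
\psi:H_R\xrightarrow{\ \bar\phi\ }B\vv\longrightarrow B\vv/B\vv u .
\]
It kills $H_R^j$ by Lemma \ref{lem:phi}, so it kills $(\mf b+(z_j))H_R$. By Lemma \ref{lem:sep} and divisibility of $\CM$, each $z_j(mh(v))$ is a unit times a product of factors $v-\zeta$ with $\zeta\in\CM$. Hence $\mf b+(z_j)$ is of point type, by \eqref{eq:cut}. By $(\mathrm A_{j-1})$, the map $\psi|_{E_R}$ is recurrent.

Define $g:E_R\to B\vv$ by $g(b)=\bar\phi(b)-\bar p(b)u$. By Lemma \ref{lem:phi}(2) and (3), $g$ takes values in $\bigoplus_{|i|<a_j}Bv^i$. By Lemma \ref{lem:phi}(1) this subspace injects into $B\vv/B\vv u$. The composite of $g$ with this injection is $\psi|_{E_R}$, so $g$ is recurrent. Say $g[v]$ kills $\mf b'H_R$, with $\mf b'$ of curve type.

The $R\vv$-linear map $b\mapsto\bar\phi(b)-\bar p(b)u$ on $H_R$ factors through $g[v]$. Therefore $\bar p(b)u=0$ for all $b\in\mf b\mf b'H_R$. Since the leading coefficient of $u$ is $1$, we obtain $\bar p(b)=0$, as required.

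\emph{Proof of $(\mathrm A_j)$.} We may assume that $\mf a=\prod_i\mf p(m_i,\zeta_i)$. The map $\psi$ induces a map $\bar\psi$ on $H_R^j/H_R^{j+1}=J\vv$, which kills $\mf aJ\vv$. Let $r=\bar\psi|_J$. We first check that $(\mathrm B_j)$ applies to $r$. Put
\[
\mf b_0=\prod_i\prod_{w\in W_0}\mf q\bigl(w(m_i)h(\zeta_i)^{-1},h\bigr),
\]
and let $\mf m\subset K$ be generated by the coefficients of the elements of $\mf b_0$.

All these ideals are defined over a Laurent polynomial ring $R_0\subset R$. Consider a complex point of $\operatorname{Spec}R_0\times T\times\C^\times$, with last two coordinates $(t,v_0)$, at which the image of $\mf a$ in $K\vv$ vanishes. At this point $v_0=\zeta_i$ and $t\,h(\epsilon\zeta_i)=w(m_i)$ for some $i$ and $w$. It follows that
\[
t\,h(\epsilon v)=w(m_i)h(\zeta_i)^{-1}h(v)\qquad\text{for all }v\in\C^\times ,
\]
so $\mf m$ vanishes at the point. By the Nullstellensatz, $\mf m^s\subset\mf aK\vv$ for some $s$. Hence $r$ kills $\mf m^sJ$, and $r[v]$ kills $\mf b_0^sJ\vv$. By $(\mathrm B_j)$, the map $(r\circ p_j)[v]$ kills $\mf b'H_R$ for some $\mf b'$ of curve type. So does $\bar\psi\circ p_j$, which factors through it.

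Now put $\psi'=\psi-\bar\psi\circ p_j$. This map is $R\vv$-linear, and it kills $H_R^j$ and $\mf a\mf b'H_R$. The polynomial $f=\prod_i(v-\zeta_i)$ lies in $\mf a$, so $\psi'$ also kills $fH_R$. The ideal $\mf a\mf b'+(f)$ contains $\mf a(\mf b'+(f))$, and so is of point type by \eqref{eq:cut}. By $(\mathrm A_{j-1})$, $\psi'|_{E_R}$ is recurrent. Hence so is $\psi|_{E_R}=\psi'|_{E_R}+r\circ p_j$.
\end{proof}

A \emph{torsion coset} in a torus is a translate of a subtorus by a point of finite order. We call a function on a coset of a lattice \emph{piecewise polynomial} if it is a finite sum of functions, each of which is polynomial on a set
\begin{equation}\label{eq:cone}
\nu_0+\Z_{\geq0}\beta_1+\dots+\Z_{\geq0}\beta_m
\end{equation}
and zero elsewhere. Here the $\beta_i$ are linearly independent lattice vectors. We write $e^\gamma\in\C[W]$ for the translation by $\gamma\in X$.

\begin{thm}\label{thm:spectrum}
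Let $x\in\bc_j$ be the longest element of $xW_I$, where $W_I$ is a finite standard parabolic subgroup. Put $D(b)=\sum_{w'\in W_I}D_x(bw')$ and
\[
\mf c=\{f\in\C[X]\mid D(fb)=0\text{ for all }b\in\C[W]\}.
\]
Then the zero set of $\mf c$ in $T$ has dimension $\rk F_j$, and it is contained in a finite union of torsion cosets of dimension at most $\rk F_j$. For each $w\in W$ the function $\gamma\mapsto D(e^\gamma w)$ is piecewise polynomial.
\end{thm}

\begin{proof}
By Lemma \ref{lem:coord}(1), $D_x$ is a finite sum of maps $l\circ g$ with $g=r\circ p_j$. We extend $r$ linearly over $R=\C[\Lambda\otimes\Q]$. By \eqref{eq:centre}, $r[v]$ kills $\mf q(mh_j(\epsilon),h_j)J_{j,R}\vv$, so $g$ is recurrent. Setting $v=1$, we find monomial points $m_1,\dots,m_s$ such that
\begin{equation}\label{eq:rec}
g(f_1\cdots f_s\,b)=0\quad\text{if }b\in R[W],\ f_i\in R[X]^{W_0},\ f_i(m_i)=0 .
\end{equation}
Each $m_i$ parametrises a torsion coset of dimension at most $\rk\Lambda\leq\rk F_j$. Taking $f_i\in\C[X]^{W_0}$, we see that the zero set of $\mf c$ lies in the union of the $W_0$-translates of these cosets, taken over all summands $l\circ g$.

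For the lower bound let $z\in\mf c\cap\C[X]^{W_0}$, and put $f(t)=z(t\,h_j(\epsilon))\in K_j$. If $y$ lies in the left cell of $x$ then $C_yw'=C_y$ in $\C[W]$ for $w'\in W_I$. Thus $D_x(zC_y)=|W_I|^{-1}D(zC_y)=0$, which says that $t_x$ does not occur in $ft_y$. The same holds for the other $y\in\bc_j$, because left cells span left ideals. So $\operatorname{tr}(ft_{x^{-1}}t_y)=0$ for all $y$, and $ft_{x^{-1}}=0$. By Lemma \ref{lem:coord}(2), all such $z$ vanish on one coset of dimension $\rk F_j$. Since $\C[X]/\mf c$ is a finite extension of $\C[X]^{W_0}/(\mf c\cap\C[X]^{W_0})$, it has dimension at least $\rk F_j$.

It remains to prove the last assertion. For $\gamma\in X$ the polynomial $\prod_{w'\in W_0}(Y-e^{w'\gamma})$ has invariant coefficients and the root $e^\gamma$. So by \eqref{eq:rec} the sequence $n\mapsto g(e^{n\gamma}b)$ satisfies a linear recurrence, independent of $b$, whose characteristic roots are monomials. For a basis $\gamma_1,\gamma_2,\dots$ of $X$, the series
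\[
\sum_{n_i\geq0}g\bigl(e^{\sum n_i\gamma_i}w\bigr)\prod_iY_i^{n_i}
\]
is therefore a polynomial divided by a product of factors $1-\zeta Y_i$ with $\zeta\in\CM$.

We expand the geometric series and apply $l$. The resulting function of $(n_i)$ is a finite linear combination of functions, each of which counts the nonnegative integer solutions of a system of congruences and linear equations with right hand side affine in $(n_i)$. Such a counting function is polynomial on each piece of a finite partition into semilinear sets \cite{Wo}, and each piece is a finite disjoint union of sets \eqref{eq:cone} \cite{Ito}. Changing the signs of the $\gamma_i$ covers all of $X$.
\end{proof}

\section{Modular transformations}\label{sec:mod}

In this section we prove Theorems \ref{thm:S} and \ref{thm:class}.

\subsection{The $S$-kernel}

The algebra $\C[Q]$ acts by translations on functions on $\la+\rho+Q$. Let $\Sigma_\la\subset\Hom(Q,\C^\times)$ be the zero set of the annihilator of $n_\la$.

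\begin{prop}\label{prop:Sigma}
Let $\kappa\in\Q_{>0}$. Then $n_\la$ is piecewise polynomial, $\dim\Sigma_\la=\df(\la)$, and $\Sigma_\la$ lies in a finite union of torsion cosets of dimension at most $\df(\la)$.
\end{prop}

\begin{proof}
The orbit $W\nu_+$ is a finite union of cosets of $X$. By Theorems \ref{thm:KT} and \ref{thm:spectrum}, $n_\la$ is piecewise polynomial and its annihilator in $\C[X]$ is $\mf c$. Write $Q=X'\oplus X''$, where $X'=Q\cap\Q X$. Since $n_\la$ is supported on one coset of $X'$, we have $\C[Q]n_\la\cong\C[X']n_\la\otimes\C[X'']$. The algebra $\C[X']/\operatorname{Ann}(n_\la)$ is a finite extension of $\C[X]/\mf c$, and $\rk X''=\ell-\rk G$. The assertions about $\Sigma_\la$ follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:S}]
The function $n_\la$ has polynomial growth. Hence
\begin{equation}\label{eq:kernel}
S_\la(\xi)=\sum_\nu n_\la(\nu)e^{-2\pi i(\nu|\xi)/\kappa}
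\end{equation}
is the product of $e^{-2\pi i(\la+\rho|\xi)/\kappa}$ with a periodic distribution $S^\circ$, and it can be paired term by term with Gaussians. The formula for $\chi_\la|S$ follows from \eqref{eq:AS} and the Gaussian integral
\[
e^{-\pi i\kappa(z|z)/\tau}g_\nu(-1/\tau,z/\tau)=(-i\tau/\kappa)^{\ell/2}\int_{\h_\R^*}e^{-2\pi i(\nu|\xi)/\kappa}g_\xi(\tau,z)\,d\xi .
\]

We regard $S^\circ$ as a distribution on the compact torus $\Hom(Q,U(1))$. An element $f\in\C[Q]$ kills $n_\la$ if and only if $fS^\circ=0$. So $S^\circ$ is supported in $\Sigma_\la$, and Proposition \ref{prop:Sigma} shows that $d=\df(\la)$ has the stated property. Conversely, if $d$ has this property, then $S^\circ$ is supported on finitely many cosets of subtori of dimension at most $d$. It has finite order, so it is killed by a power of their ideal. Therefore $\df(\la)=\dim\Sigma_\la\leq d$.
\end{proof}

\subsection{Quasi-modular representations}

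For a function $\Theta(\tau,z)$ and $\gamma\in SL_2(\Z)$, define $\Theta\|\gamma$ by \eqref{eq:slash} with $\kappa$ in place of $k$ and an extra factor $(c\tau+d)^{-\ell/2}$. Then $\Theta_\la\|\gamma$ is a nonzero multiple of $A\cdot(\chi_\la|\gamma)$. So $L(\la)$ is quasi-modular exactly when the span $U$ of the functions $\Theta_\la\|\gamma$ is finite dimensional.

\begin{proof}[Proof of Theorem \ref{thm:class}]
$(3)\Rightarrow(2)$. We have $\kappa\in\Q_{>0}$, and $\la\in Q\otimes\Q$ because the integral roots have full rank. By Proposition \ref{prop:Sigma}, $\Sigma_\la$ is a finite set of torsion points. So there is an $N$ such that $(e^{N\beta}-1)^N$ kills $n_\la$ for all $\beta\in Q$. Thus $n_\la$ is polynomial on each coset of $NQ$, which is (2).

$(2)\Rightarrow(1)$. The translates of a theta series span a finite dimensional space \cite[Chapter 13]{Kac}. For the derivative $\partial_y$ in a direction $y\in\h$ we have
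\[
(\partial_y\Theta)\|\gamma=\bigl((c\tau+d)\partial_y+2\pi i\kappa c(y|z)\bigr)(\Theta\|\gamma).
\]
So $U$ lies in the space obtained from finitely many theta series by applying polynomials of bounded degree in $\tau$, $z$ and $\partial_z$.

$(1)\Rightarrow(3)$. Suppose first that $\kappa\notin\Q_{>0}$, and fix $\tau$. By Theorem \ref{thm:KT}, $\Theta_\la\|\left(\begin{smallmatrix}1&0\\n&1\end{smallmatrix}\right)$ is the product of $e^{-\pi i\kappa n(z|z)/(n\tau+1)}$ with a nonzero finite sum of exponentials of linear forms in $z$. The quadratic exponents are distinct, so these functions are linearly independent. Thus (1) forces $\kappa\in\Q_{>0}$.

Choose a lattice $L\subset\h_\R$ of full rank with $(L|Q)\subset\Z$, $\kappa L\subset Q$ and $\kappa(L|L)\subset2\Z$. The group $L^2=\Z^2\otimes L$ acts on functions by
\[
\bigl((y,y')\Theta\bigr)(\tau,z)=e^{\pi i\kappa((y|y)\tau+2(y|z))}\Theta(\tau,z+y\tau+y'),
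\]
and $SL_2(\Z)$ normalises this action through its action on $\Z^2$. We have $(y,0)g_\nu=g_{\nu+\kappa y}$, and $\Theta_\la$ is an eigenvector of $0\oplus L$. Hence $\Theta_\la\|\gamma$ is an eigenvector of $(c,d)\otimes L$.

Let $\Sigma\subset\Hom(L^2,\C^\times)$ be the zero set of the annihilator of $U$ in $\C[L^2]$. It is stable under $SL_2(\Z)$. Since $U$ is spanned by finitely many translates, $\Sigma$ is contained in a finite union of sets $\Sigma_i$. Here $\Sigma_i$ consists of the characters with a given restriction to $b_i\otimes L$, for some nonzero $b_i\in\Z^2$. Choose $\gamma$ which takes none of the lines $\Q b_i$ to one of these lines. Then all the intersections $\Sigma_i\cap\gamma\Sigma_{i'}$ are finite, and so $\Sigma=\Sigma\cap\gamma\Sigma$ is finite. In particular the annihilator of $n_\la$ in $\C[\kappa L]$ has finite codimension. By Proposition \ref{prop:Sigma}, $\df(\la)=0$.
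\end{proof}

\section{Asymptotics of characters}\label{sec:asym}

In this section we prove Theorem \ref{thm:asym}. The terms of $\Theta_\la$ may cancel to all orders in $\beta$, so an ordinary asymptotic expansion does not suffice.

We use the following result. A function is \emph{constructible} if it is a sum of products of globally subanalytic functions and logarithms of positive such functions. Parametric integrals of constructible functions are constructible \cite[Theorem 1.3]{CM}. We apply this to real and imaginary parts.

\begin{lemma}\label{lem:asym}
Let $f$ be piecewise polynomial on a coset of $Q$ in $\h_\R^*$, and suppose that $\Phi(\beta)=\sum_\nu f(\nu)e^{-\pi\beta|\nu|^2}$ is not identically zero. Then $\Phi(\beta)\sim C\beta^{n/2}e^{-\pi r_0/\beta}$ as $\beta\downarrow0$, for some $C\neq0$, $n\in\Z$ and $r_0\in\Q_{\geq0}$.
\end{lemma}

\begin{proof}
Let $\hat f(\xi)=\sum f(\nu)e^{-2\pi i(\nu|\xi)}$, and let $\sigma$ be the direct image of this tempered distribution under $\xi\mapsto r=|\xi|^2$. Then
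\begin{equation}\label{eq:laplace}
\Phi(\beta)=\beta^{-\ell/2}\langle\sigma,e^{-\pi r/\beta}\rangle .
\end{equation}
So $\sigma\neq0$. Let $r_0$ be the least point of its support.

\emph{Step 1: existence of a leading term.} Up to constants, $\sum_{n\geq0}n^je^{-2\pi inx}$ is a derivative of $\log(1-e^{-2\pi ix})$. The latter function is locally integrable, and it is constructible on bounded intervals. By \eqref{eq:cone}, $\hat f$ is a finite sum of exponentials times derivatives of products of such functions, taken in independent variables $x=(\beta_i|\xi)$.

For large $N$ the $N$-fold primitive of $\sigma$,
\[
\sigma_N(r)=\bigl\langle\hat f,(r-|\xi|^2)_+^{N-1}\bigr\rangle/(N-1)!\,,
\]
is continuous and has polynomial growth. Integration by parts and \cite{CM} show that it is constructible on bounded intervals. It vanishes for $r\leq r_0$ and on no interval $(r_0,r_0+\varepsilon)$. For small $s>0$, then, $\sigma_N(r_0+s)$ is a nonzero polynomial in $\log s$ whose coefficients are convergent Puiseux series. Let its leading term be a multiple of $s^a(\log s)^b$, where $a>0$.

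Let $\varphi$ be a smooth function with small support which equals $1$ near $r_0$. The standard endpoint asymptotics of Laplace and Fourier integrals give
\begin{align}
\langle\sigma,e^{-tr}\rangle&\sim C_1\,t^{N-a-1}(\log t)^be^{-tr_0},\label{eq:lap}\\
\langle\sigma,\varphi(r)e^{itr}\rangle&\sim C_2\,t^{N-a-1}(\log t)^be^{itr_0}\label{eq:four}
\end{align}
as $t\to+\infty$, with $C_1,C_2\neq0$.

\emph{Step 2: the shape of the leading term.} We claim that for every $\psi\in C_c^\infty(\h^*_\R)$ the function $\langle\hat f,\psi e^{it|\xi|^2}\rangle$ has an asymptotic expansion
\begin{equation}\label{eq:osc}
\sum_re^{itr}\sum_{n\leq n_0}C_{r,n}t^{n/2},
\end{equation}
where $r$ runs over a finite subset of $\Q$.

Near a point $p$, the distribution $\hat f$ is a finite sum of smooth multiples of distributions $\omega=\prod_i(x_i-i0)^{-k_i}$. Here the $x_i$ are affine coordinates centred at $p$, we have $k_i\geq0$, and the hyperplane $x_i=0$ is rational whenever $k_i>0$. We prove the claim for distributions of this local form on any rational affine subspace, by induction on its dimension. Using a partition of unity, we may consider one $\omega$ and assume that $\psi$ is supported near $p$.

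Suppose that $\partial|\xi|^2/\partial x_i\neq0$ at $p$ for some $i$. We integrate first in $x_i$, using the phase as the variable. Up to an error which decays rapidly together with its derivatives in the other variables, the result is either zero or a residue at $x_i=0$. The residue is a polynomial in $t$ whose coefficients give integrals of the same kind over that hyperplane. So induction applies.

Otherwise $p$ is the point of the subspace nearest to the origin. Then $|p|^2\in\Q$, and $|\xi|^2=|p|^2+P(x)$ with $P$ a positive definite quadratic form. The distribution $\omega$ is homogeneous of degree $-\sum k_i$. Our integral is therefore $e^{it|p|^2}$ times a power of $t^{1/2}$ times
\[
\bigl\langle\omega e^{iP},\psi(t^{-1/2}x)\bigr\rangle .
\]
The Euler vector field multiplies $\omega e^{iP}$ by $2iP-\sum k_i$. Repeated integration by parts outside a ball shows that $\omega e^{iP}$ extends continuously to symbols of every order. The remainder of order $M$ in the Taylor expansion of $\psi(t^{-1/2}x)$ is $O(t^{-M/2})$ as a symbol of order $M$. This proves the claim.

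Now take $\psi(\xi)=\varphi(|\xi|^2)$ and compare \eqref{eq:osc} with \eqref{eq:four}. We obtain $b=0$, $2a\in\Z$ and $r_0\in\Q$. The lemma follows from \eqref{eq:laplace} and \eqref{eq:lap}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:asym}]
In both cases the trace converges. It is an exponential in $\beta$ times a series of positive terms, so it is not zero. In the first case \eqref{eq:AS} gives
\[
A(i\beta,-i\beta y)\sim C\beta^{-\ell/2}e^{-\pi\dim\g/12\beta},
\]
where $C$ is a nonzero multiple of $\prod_{\al\in\Delta_+}\sin\pi\al(y)$, and we have
\[
\Theta_\la(i\beta,-i\beta y)=e^{\pi\beta\kappa(y|y)}\sum_\nu n_\la(\nu)e^{-\pi\beta(\nu-\kappa y|\nu-\kappa y)/\kappa}.
\]
In the second case $n_\la$ is anti-invariant under the Weyl group $W_\g$ of $\g$. Weyl's dimension formula gives, with $\eta$ the Dedekind function,
\begin{equation}\label{eq:unfl}
\chi_\la(\tau,0)=\frac{\eta(\tau)^{-\dim\g}}{|W_\g|}\sum_\nu n_\la(\nu)\prod_{\al\in\Delta_+}\frac{(\nu|\al)}{(\rho|\al)}\;q^{(\nu|\nu)/2\kappa}.
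\end{equation}

If $\kappa\notin\Q_{>0}$ the sums are finite, hence entire in $\beta$, and the theorem holds with $\mathbf g=\dim\g$. Let $\kappa\in\Q_{>0}$. The imaginary part of $\la$ is orthogonal to the integral roots. So replacing each $\nu$ by its real part changes the sum by a factor which tends to $1$. Proposition \ref{prop:Sigma} and Lemma \ref{lem:asym} now give the result, with $\mathbf g=\dim\g-12\kappa r_0$.
\end{proof}

\begin{rem}
If $\la$ is dominant integral and $\df(\la)=0$, then the sum in \eqref{eq:unfl} is a combination of theta series with polynomial coefficients. Hence $\eta^{\dim\g}\chi_\la(\tau,0)$ is a sum of quasimodular forms on a congruence subgroup.
\end{rem}

\section{Quasi-lisse affine vertex algebras}\label{sec:QL}

In this section we prove Theorem \ref{thm:QL}. Recall that $L_k(\g)$ is quasi-lisse if and only if its associated variety lies in the nilpotent cone \cite{AK}.

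\subsection{Twisting functors}

We use Arkhipov's twisting functors on the category $\mathcal O$ of $\widehat\g$. See \cite{AS} and, for the affine case, \cite{Ara04,Ara14}. Let $s$ be a simple reflection and $f_s$ the corresponding negative Chevalley generator. Then $T_sM$ is the cokernel of $M\to M[f_s^{-1}]$, with the action twisted by the Tits automorphism lifting $s$. We need the following standard properties.
\begin{enumerate}
\item[(T1)] $T_s$ is right exact. It has a right adjoint $G_s$, obtained by conjugating $T_s$ with the duality of $\mathcal O$.
\item[(T2)] Let $T_w$ be the composite along a reduced word for $w$, and let $\mf n_w$ be the sum of the negative root spaces which $w$ makes positive. Then $T_wM\cong U(\mf n_w)^*\otimes_{U(\mf n_w)}M$ as a vector space, where $*$ denotes the graded dual. The module $T_wM(\nu-\rho)$ has the character of $M(w\nu-\rho)$.
\end{enumerate}
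We write $n_M=\sum_\mu[M:L(\mu)]n_\mu$. Let $M'\subset M$ be the $f_s$-torsion submodule. Comparing characters over $\C[f_s]$ gives
\begin{equation}\label{eq:twist}
n_{T_sM}=s\cdot n_{M/M'} .
\end{equation}
For $M=L(\mu)$, either $M'=0$, or $M'=M$ and $s\cdot n_\mu=-n_\mu$. It follows that every irreducible subquotient of $T_sM$ occurs in $T_sL$ for some irreducible subquotient $L$ of $M$. By (T1) the same is true of $G_sM$.

\begin{lemma}\label{lem:Vmod}
If $M\in\mathcal O$ is an $L_k(\g)$-module, then so is $T_sM$.
\end{lemma}

\begin{proof}
Let $\mathcal I$ be the span of the modes of the maximal ideal of the universal affine vertex algebra. By the commutator formula, real root vectors preserve $\mathcal I$ and act locally nilpotently on it. So for $b\in\mathcal I$, the operator $bf_s^{-n}$ is a finite sum $\sum_if_s^{-n-i}b_i$ with $b_i\in\mathcal I$. Hence $\mathcal I$ kills the smooth module $M[f_s^{-1}]$. The Tits automorphism is a product of exponentials of real root vectors, so it preserves $\mathcal I$.
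\end{proof}

\begin{lemma}\label{lem:a}
Let $\kappa\in\Q_{>0}$, and suppose that $L(\mu)$ occurs in $T_sL(\la)$. Then $a(x_\mu)\leq a(x_\la)$, and equality implies $\df(\mu)=\df(\la)$.
\end{lemma}

\begin{proof}
The numerator of $T_sL(\la)$ is $s\cdot n_\la$. Suppose that the root of $s$ is not integral. Then $s$ carries the positive integral roots of $\la$ to those of $\la'=s(\la+\rho)-\rho$. It thus identifies $(W(\la),W_I,x_\la)$ with the corresponding data for $\la'$. Theorem \ref{thm:KT} gives $s\cdot n_\la=n_{\la'}$, so $\mu=\la'$ and both invariants are unchanged.

Otherwise $s$ is a simple reflection of $W(\la)$, and $D_x(sw)=\sum_yD_x(sC_y)D_y(w)$. After summation over $W_I$, only those $y$ which are longest in $yW_I$ survive. By Theorem \ref{thm:KT}, $x_\la\leq_Lx_\mu$. The assertion now follows from the properties of $a$ recalled in Section \ref{sec:J}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:QL}}

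$(1)\Rightarrow(2)$. The Zhu algebra of $L_k(\g)$ is a quotient of $U(\g)$ whose associated variety is nilpotent. The centre of $U(\g)$ therefore acts through a finite dimensional quotient, and there are only finitely many irreducible highest weight $L_k(\g)$-modules. By \eqref{eq:twist} and Lemma \ref{lem:Vmod}, the span of their numerators is stable under the Weyl group of $\widehat\g$. In particular the $\kappa Q^\vee$-translates of each such $n_\la$ span a finite dimensional space. So $n_\la$ has infinite support, and $\kappa\in\Q_{>0}$ by Theorem \ref{thm:KT}. Now $Q\cap\kappa Q^\vee$ has finite index in $Q$, so $\Sigma_\la$ is finite. By Proposition \ref{prop:Sigma} and Theorem \ref{thm:class}, $L(\la)$ is quasi-modular.

The implication $(2)\Rightarrow(3)$ is trivial.

$(3)\Rightarrow(1)$. Put $V=L_k(\g)$ and $a_0=a(x_0)$. By Theorem \ref{thm:class}, $\kappa\in\Q_{>0}$ and $\df(0)=0$. Suppose that $V$ is not quasi-lisse. By \cite[Sections 1.5 and 2]{ADS} there is then a maximal parabolic subalgebra $\mf l\oplus\mf u$ of $\g$ whose Wakimoto homomorphism factors through $V$. This is a homomorphism of vertex algebras
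\[
V\longrightarrow\mathcal D^{\mathrm{ch}}(\exp\mf u)\otimes V',
\]
where $V'$ is a tensor product of a Heisenberg algebra and simple affine vertex algebras. The currents of $\mf u$ act by the regular action on the first factor, which is an algebra of chiral differential operators. In particular the target is a free $U(t^{-1}\mf u[t^{-1}])$-module, with a basis containing the vacuum.

Choose $\gamma\in Q^\vee$ orthogonal to the roots of $\mf l$ and positive on those of $\mf u$, with $\kappa\gamma\in X$. Let $w_n\in W(0)$ be the translation by $-n\kappa\gamma$. Then $\mf n_{w_n}$ is spanned by the vectors $e_\al t^{-i}$, where $\al$ is a root of $\mf u$ and $1\leq i\leq n(\al|\gamma)$. So $\mf n_{w_n}\subset t^{-1}\mf u[t^{-1}]$, and there is a $U(\mf n_{w_n})$-linear map $V\to U(\mf n_{w_n})$ sending the vacuum to $1$. By (T2), $T_{w_n}V\neq0$ for all $n\geq1$.

The module $T_{w_n}V$ is a quotient of $T_{w_n}M(0)$. So each of its irreducible subquotients $L(\mu)$ satisfies $\mu+\rho\in W(0)\rho$ and, comparing conformal weights,
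\[
|\mu+\rho|\geq|\rho-n\kappa\gamma| .
\]
By Lemma \ref{lem:a}, either $a(x_\mu)<a_0$ or $\df(\mu)=0$. Only finitely many elements of $W(0)$ lie in finite cells, so the second possibility does not occur when $n$ is large.

For such $n$, let $G_{w_n}$ be the right adjoint of $T_{w_n}$. By Lemma \ref{lem:a} again, every irreducible subquotient $L(\mu)$ of $G_{w_n}T_{w_n}V$ has $a(x_\mu)<a_0$. But the adjunction map $V\to G_{w_n}T_{w_n}V$ is nonzero, so $V=L(0)$ is one of these subquotients. This contradiction completes the proof.\qed

\section{Examples}

\subsection{Type $A$}

Let $\g=\mf{sl}_{\ell+1}$. The simple factors of $G$ are of type $A$, so only the regular orbit is distinguished, and its cell is $\{1\}$. The condition $x_\la=1$ means that $\la+\rho$ is regular dominant. So in type $A$ a module is quasi-modular if and only if it is admissible.

For $\ell\geq2$ the vacuum module of level $-1$ has $x_0=s_0$. The orbit is subregular and the defect is $1$, for every $\ell$. This agrees with the formula of \cite{KW18}, in which the numerator is summed over a half space.

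\subsection{The vertex algebra $L_{-2}(D_4)$}

Here $x_0=s_0s_2$, where $2$ labels the central node. This element lies in the subregular cell, which is finite, so the defect is $0$. The numerator is known to have linear coefficients \cite{KW18,BKK}. By Theorem \ref{thm:QL}, the table of quasi-lisse levels in \cite[Theorem 1.1]{ADS} is also the complete list of non-critical levels at which the vacuum module is quasi-modular.

\subsection{Type $F_4$}

Let $\kappa$ be a positive integer, and let $\la+\rho$ be integral and dominant for $\widehat\g$, with stabiliser $W_I$. Then $x_\la$ is the longest element of $W_I$, and $a(x_\la)$ is the number of reflections in $W_I$. The orbits with $a\leq4$ are as follows.
\[
\begin{array}{c|cccccc}
\text{orbit}&F_4&F_4(a_1)&F_4(a_2)&B_3&C_3&F_4(a_3)\\\hline
a&0&1&2&3&3&4\\
\text{defect}&0&0&0&1&1&0
\end{array}
\]
If $I$ has type $A_2$, then $L(\la)$ is not quasi-modular, and its $S$-transform has one-dimensional continuous spectrum. If $I$ has type $B_2$ or $A_2\times A_1$, then $L(\la)$ is quasi-modular. In the latter cases two infinite cells lie between $x_\la$ and the identity, so the conclusion does not come from a cell quotient of finite rank.

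\end{document}
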